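\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\bf The Ionization Conjecture in Non-relativistic Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An atom with nuclear charge $Z$ and $N$ electrons, coupled to the quantized radiation field, is known to have a ground state if $N<Z+1$. We prove that it has {\it no ground state} if $N>Z+C$, and that the ionization energy of the neutral atom is at most $C$ Rydberg. The electrons have spin, there is no infrared cutoff, and the ultraviolet cutoff is any fixed multiple of $mc^2$. The fine-structure constant $\al$ is assumed small and $Z\al$ bounded. The constant $C$ depends on neither $Z$ nor $\al$, although the self-energy of each electron is of the order of $1/\al$ Rydberg.
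\end{abstract}

\section{INTRODUCTION}

A theory of atoms should explain why neutral atoms exist and why highly negative ions do not. For non-relativistic quantum electrodynamics (QED) the first question is settled. Bach, Fr\"ohlich and Sigal \cite{BFS} constructed ground states at small coupling. Griesemer, Lieb and Loss \cite{GLL} showed that, at any coupling, a binding condition implies the existence of a ground state. That condition was verified for helium at small coupling by Barbaroux, Chen and Vugalter \cite{BCV}, and for all $N<Z+1$ by Lieb and Loss \cite{LL1}. This paper is about the second question. We know of no published upper bound on the number of bound electrons in this model.

Without the field the problem has a long history. Ruskai \cite{R} and Sigal \cite{Si} proved that the number is finite, and Lieb \cite{L} that it is less than $2Z+1$; see \cite{N,HPS} for smaller coefficients. Asymptotic neutrality was proved in \cite{LSST} and made quantitative in \cite{FS,SSS}. The {\it ionization conjecture} states that the excess charge $N-Z$ and the ionization energy stay bounded as $Z$ grows. Solovej \cite{So} proved it in Hartree--Fock theory. For the Schr\"odinger equation, molecules included, it was proved in a recent preprint of OpenAI \cite{O}.

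We prove the conjecture for atoms in QED, in the range where a non-relativistic description of the electrons is appropriate: $\al$ is small, $Z\al$ is bounded, and the photon energies are cut off at a multiple of $mc^2$. Ground states at the ionization threshold are covered too.

The field is not a small perturbation in this problem. In atomic units each electron has a self-energy of order $1/\al$, so the field shifts the total energy by an amount of order $Z/\al$. The last electron is bound by an energy of order one or less, and it may be arbitrarily far from the nucleus. Far out, therefore, no finite order of perturbation theory is accurate enough, and the self-energy must be subtracted {\it exactly}. Near the nucleus an error of order one per electron is harmless, but an error equal to a fixed small fraction of the nuclear attraction would destroy screening.

The proof has three parts. In Sections 3 and 4 we bound the photon density of a ground state in terms of the positions of the electrons. We then detach one electron together with its photons, using the Fock space localization of \cite{DG} with a radius that depends on the configuration. The outcome is a version of Lieb's inequality \cite{L} for the outer electrons, with the exact self-energy. It implies $N\le C/\al$.

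In Section 5 we use this preliminary bound to show that one electron can be dressed or undressed, anywhere in the atom, with an error of order one.

In Section 6 we bound the screened potential from above and below by multiples of $|x|^{-4}$. Such bounds, combined with Lieb's argument in the exterior, are the basis of \cite{So}. As in \cite{O}, we work with the largest bound $N$, insert an electron into a hole, and count the inner electrons by means of a positive subsolution. The proof in \cite{O} exchanges many electrons at once and compares them with Thomas--Fermi theory, with its sharp constant. We move one electron at a time, need no sharp constant, and apply the maximum principle to operator inequalities. This is what allows the argument to absorb the errors caused by the field. No result of \cite{O} is used.

Section 7 combines the three parts, and the Appendix contains two auxiliary estimates. Unlike the existence theorems of \cite{GLL,LL1}, ours requires small $\al$, and we have not computed the constants. We say nothing about $Z\to\infty$ at fixed $\al$.

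\section{DEFINITIONS AND MAIN THEOREM}

We set $\hbar$, twice the electron mass, and the elementary charge equal to one. The Rydberg is then $1/4$, the speed of light is $1/\al$, and the Compton wavelength is of order $\al$. With $x_{ij}=x_i-x_j$, the Hamiltonian is
\begin{equation}\label{ham}
H_N=\sum_{j=1}^N\Big(D_j^2-\frac Z{|x_j|}\Big)+\sum_{i<j}\frac1{|x_{ij}|}+H_f ,
\qquad D_j=\sigma_j\cdot v_j,\quad v_j=p_j+A(x_j).
\end{equation}
Thus $D_j^2=v_j^2+\sigma_j\cdot B(x_j)$ with $B=\curl A$. It acts in $\mathcal H_N=\bigwedge^NL^2(\R^3;\C^2)\otimes\mathcal F$, and its form domain is that of $\sum p_j^2+H_f$. Following \cite{LL2}, we let $\mathcal F$ be the Fock space over $L^2(\R^3;\C^3)$. The longitudinal photons are decoupled and affect neither the energies nor the existence of a ground state.

The field energy is $H_f=d\Gamma(\omega)$ with $\omega(k)=|k|/\al$. With $\phi(f)=a(f)+a^*(f)$, the components of the vector potential are
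\begin{equation}
A_a(x)=\phi(G_{a,x}),\qquad
G_{a,x}(k)=\frac{\sqrt\al}{2\pi}\,\frac{\widehat\chi(\al k)}{\sqrt{|k|}}
\Big(\mathbf e_a-\frac{k_ak}{k^2}\Big)e^{-ik\cdot x}.
\end{equation}
We write $B_a(x)=\phi(\widetilde G_{a,x})$. As in \cite{LL1}, $\widehat\chi$ is a fixed real, radial, smooth function of compact support. The radius of its support, which is arbitrary, is the ultraviolet cutoff in units of $2mc$.

Let $E(N)$ be the bottom of the spectrum of $H_N$, and $E^0(N)$ the same quantity for $Z=0$. A ground state is an eigenvector with eigenvalue $E(N)$. The self-energy is $e_0=E^0(1)$, and $0\le e_0\le C/\al$. We use two known facts.

(A) $E(N)\le E(N')+E^0(N-N')$ for $0\le N'<N$ \cite{G}.

(B) If all these inequalities are strict, $H_N$ has a ground state \cite[Theorem 2.1]{GLL}.

\noindent
Both are stated for a sharp cutoff, but its shape plays no role; see \cite[Section 2]{GLL} and \cite{LL1}. By (A), the {\it ionization energy}
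$$I(N)=E(N-1)+e_0-E(N)$$
is nonnegative. Let $N_{\max}$ be the supremum of those $N$ for which $H_N$ has a ground state. By \cite{LL1}, $N_{\max}\ge Z$.

\begin{thm}[Bounded ionization]\label{main}
For every $\widehat\chi$ and every $\kappa>0$ there are $\al_0>0$ and $C<\infty$ such that, if $0<\al\le\al_0$ and $1\le Z\le\kappa/\al$, then
$$N_{\max}\le Z+C,\qquad\text{and}\qquad I(N)\le C\quad\text{for } Z\le N\le N_{\max}.$$
\end{thm}

From now on $Z\al\le\kappa$ and $\al$ is small. Constants $c,C$, and those implied by $\lesssim$, depend only on $\widehat\chi$ and $\kappa$. Operator inequalities are meant as forms. For a vector or a length $x$ we put
$$\br x=|x|+\al .$$
We write $X=(x_1,\dots,x_N)$. Then $|\psi|$ is the norm of $\psi(X)$ in spin and Fock space, and $\E$ is the expectation in the normalized state under discussion. Set
$$K_N=H_N-E(N),\qquad U_j=\sum_{i\ne j}|x_{ij}|^{-1},\qquad V_j=Z/|x_j|-U_j ,$$
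and abbreviate $K=K_N$. If $K_{N-1}$ acts on the photons and on the electrons other than $j$, then
\begin{equation}\label{split}
K+V_j=K_{N-1}+D_j^2-e_0+I(N).
\end{equation}
We also use this on vectors that are antisymmetric only in those $N-1$ electrons. There $K_{N-1}\ge0$ still holds, while $K\geq 0$ need not. For real, bounded, Lipschitz $F(X)$ we have the localization formula
\begin{equation}\label{ims}
(F\psi,KF\psi)=\re(F^2\psi,K\psi)+(\psi,|\nabla F|^2\psi).
\end{equation}
The first term on the right vanishes if $\psi$ is a ground state, whether or not $F$ is symmetric. By the diamagnetic inequality, Hardy's inequality holds with $v_j$ in place of $p_j$.

Finally, let $m(k)$ be smooth for $k\ne0$ and homogeneous of degree $-s>-3$, and let $g$ be smooth on $[0,\infty)$. Then, for $\tau\ge0$,
\begin{equation}\label{kernel}
\Big|\int m(k)g(\al|k|)\widehat\chi(\al k)e^{-\tau|k|+ik\cdot x}dk\Big|\le C_{m,g}\,(\tau+\br x)^{s-3}.
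\end{equation}
Indeed, by partial integration the dyadic shell $|k|\approx q$ contributes at most $C_Mq^{3-s}(1+q\tau+q\br x)^{-M}$ for every $M$.

\section{THE PHOTON CLOUD OF A GROUND STATE}

In this section and the next, $\Psi$ is a normalized ground state of $H_N$. Nothing is assumed about the size of $N$ or the decay of $\Psi$.

\begin{lm}[Velocity bound]\label{vel}
Let $F(X)$ be real, bounded, Lipschitz, and symmetric in the variables other than $x_j$. Then
$$\|Fv_j\Psi\|^2+\E[F^2U_j]\lesssim\E\big[\al^{-1}(1+\br{x_j}^{-1})F^2+|\nabla F|^2\big].$$
\end{lm}

\begin{proof}
Let $n$ be arbitrary and let $0\le f\le1/2$ be Lipschitz on $\R^3$. Apply (\ref{ims}) to the partition of unity $\prod_{i\in S}f(x_i)\prod_{i\notin S}(1-f(x_i)^2)^{1/2}$, $S\subset\{1,\dots,n\}$. On the piece labeled $S$ we have $K_n\ge\sum_{i\in S}(D_i^2-Z/|x_i|-e_0)$, by (A). Summation over $S$ gives
\begin{equation}\label{locD}
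\sum_iD_if(x_i)^2D_i\lesssim K_n+\sum_i\Big[\Big(\frac1\al+\frac Z{|x_i|}\Big)f(x_i)^2+|\nabla f(x_i)|^2\Big].
\end{equation}

Fix $y\in\R^3$ and put $w(x)=\al^2\br{x-y}^{-2}$. The Weyl operator that shifts $a(k)$ by $\mp\omega^{-1}\widetilde G_{a,y}(k)$ turns $H_f$ into $H_f\mp B_a(y)+O(1/\al)$. It adds to $A$ a classical field $\xi$ with $|\xi|+\al|\nabla\xi|\lesssim w$, by (\ref{kernel}). A gauge transformation with the function $\xi(0)\cdot x$, cut off at $|x|\approx\al$, replaces $\xi$ by a field bounded by $Cfw^{1/2}$, where $f=\frac12w^{1/2}\min\{1,|x|/\al\}$. The transformed $K_n$ is nonnegative, so Schwarz's inequality gives
$$\pm B_a(y)\lesssim K_n+\al^{-1}+\sum_i\big[\al D_if(x_i)^2D_i+\al^{-1}w(x_i)\big].$$
For this $f$ the square bracket in (\ref{locD}) is $\lesssim\al^{-2}w(x_i)$. Hence
$$\pm B_a(y)\lesssim K_n+\al^{-1}+\sum_i|x_i-y|^{-1}.$$
Take $n=N-1$ and $y=x_j$. By (\ref{split}),
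$$v_j^2+U_j\lesssim K_{N-1}+D_j^2+U_j+\al^{-1}\le K+Z/|x_j|+C/\al .$$
Now $Z/|x|\le\delta|x|^{-2}+C_\delta/(\al\br x)$, and the first term is absorbed by Hardy's inequality. Evaluate the result in $F\Psi$ and use (\ref{ims}).
\end{proof}

We next fix the weight for Lieb's argument. Let $0\le\zeta\le1$ be smooth, $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For $R\ge2$ and $0<\eta\le1/2$ put
$$\varrho(x)=\zeta(|x|/R)^6\frac{|x|}{1+\eta|x|},\qquad \varrho_j=\varrho(x_j),\qquad \one_j=\one(|x_j|\ge2).$$
Then $|\nabla\varrho|\lesssim\min\{1,\varrho^{5/6}\}$ and $|\nabla\sqrt{\varrho_j}|\lesssim\one_j$. All our estimates are uniform in $R$ and $\eta$. Let $N_r$ be the number of electrons with $|x_j|>r$, and let $U_j^<$ be the part of $U_j$ with $|x_{ij}|<1$. The error we can afford is
\begin{equation}\label{budget}
\mathcal E=\sum_j\E\big[\varrho_j(\al^{1/4}U_j^<+\al U_j)\big]+(1+\al N)\,\E N_1+\al^2N^2 .
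\end{equation}
Call $Y_j$ {\it admissible} if $\sum_j\E Y_j\lesssim\mathcal E$. Define
$$u_j=\sum_{i\ne j}\frac1{\br{x_{ij}}}+\frac{N^{1/2}}{\br{x_j}},\qquad
S_j=\sum_{i\ne j}\frac1{\br{x_{ij}}^{3/2}}+\frac{N^{1/2}}{\br{x_j}^{3/2}},\qquad d_j=\tfrac18S_j^{-2/3}.$$
The length $d_j$ will be the radius of the photon cloud assigned to electron $j$. It satisfies $8d_j\le\br{x_j}$ and $8d_j\le\br{x_{ij}}$ for $i\neq j$. Moreover $1/d_j\lesssim u_j$ and $|\nabla d_j|\lesssim1$.

\begin{lm}[Admissible errors]\label{adm}
The following are admissible:

(a) $\one_j$, \ $\al\one_j(U_j+u_j)$ and $\al\varrho_ju_j$;

(b) $\al\varrho_j\sum_{i\ne j}\br{x_{ij}}^{-2}$ and $\al^2\varrho_j|\nabla u_j|^2/u_j$;

(c) $\al^2\varrho_ju_j^2$ and $\al^2\,v_j\cdot\varrho_ju_jv_j$;

(d) $\al^2\varrho_jS_j\br{d_j}^{-3/2}$, and hence $\al^2\varrho_j\br{d_j}^{-3}$.
\end{lm}

\begin{proof}
For (a), use Lemma \ref{vel} with $F=\zeta(|x_j|)$.

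For (b), let $f_i=1-\zeta(|x_{ij}|/\sqrt\al)$. Apply Hardy's inequality in $x_j$ to each $\sqrt{\varrho_j}f_i\Psi$, and then Lemma \ref{vel} with $F^2=\varrho_j\sum_{i\ne j}f_i^2$. This gives
\begin{align*}
\E\Big[\varrho_j\sum_{i\ne j}\frac{f_i^2}{|x_{ij}|^2}\Big]
&\lesssim\E\Big[(\al^{-1}\varrho_j+\one_j)\sum_{i\ne j}\one(|x_{ij}|<2\sqrt\al)\Big]\\
&\lesssim\E\big[\al^{-1/2}\varrho_jU_j^<+\al^{1/2}\one_jU_j\big].
\end{align*}
For $|x_{ij}|\ge\sqrt\al$ we have $|x_{ij}|^{-2}\le\al^{-1/2}|x_{ij}|^{-1}$. Therefore
\begin{equation}\label{near}
\al^{3/4}\varrho_j\sum_{i\ne j,\ |x_{ij}|<1}|x_{ij}|^{-2}\quad\text{is admissible.}
\end{equation}
This implies (b), because $|\nabla u_j|^2/u_j\lesssim\sum_{i\ne j}\br{x_{ij}}^{-3}+N^{1/2}\br{x_j}^{-3}$.

Part (c) follows from Lemma \ref{vel} with $F^2=\varrho_ju_j$, since $u_j^2\le2u_jU_j+2N\br{x_j}^{-2}$.

For (d), let $S_j^<$ be the part of the sum in $S_j$ with $|x_{ij}|<1$. Where $\varrho_j\neq0$ we have $S_j\le S_j^<+u_j$, so
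$$\al^2S_j\br{d_j}^{-3/2}\lesssim\min\{\al^2S_j^2,\al^{1/2}S_j\}\lesssim\al^{1/2}S_j^<+\al^2u_j^2 .$$
Now use $\al^{1/2}s^{-3/2}\le\al^{1/4}s^{-1}+\al^{3/4}s^{-2}$, (\ref{near}) and (c).
\end{proof}

Let $a(y)$ be the annihilation operator in position space; its vector index is suppressed. We shall measure the photon density with the weight $M_j=g_j/h$, where
$$h(y)=\sum_i\br{y-x_i}^{-3/2}+N^{1/2}\br y^{-2},\qquad
g_j(y)=\frac{\br{y-x_j}}{(d_j+\br{y-x_j})^{7/2}} .$$

\begin{thm}[Photon density bound]\label{cloud}
$$\mathcal N:=\frac1\al\sum_j\int\big\|(\varrho_jM_j(y))^{1/2}a(y)\Psi\big\|^2dy\ \lesssim\ \mathcal E .$$
\end{thm}

\begin{proof}
{\bf Step 1.} We start from the pull-through formula $(K+\omega(k))a(k)\Psi=-[a(k),\sum D_i^2]\Psi$; see \cite{BFS,GLL}. Write the resolvent as an integral over $t=\al\tau$ and take the Fourier transform. Then $a(y)\Psi=-\al\int_0^\infty f_\tau(y)\,d\tau$, where
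\begin{equation}\label{pull}
f_\tau(y)=e^{-tK}J\Psi,\qquad J=\sum_i\big(2\xi(x_i)\cdot v_i+\sigma_i\cdot\curl\xi(x_i)\big).
\end{equation}
The real vector field $\xi(x)$ is the value at $y$ of $e^{-\tau|k|}G_x$ in position space. Put $\rho=\tau+\al$ and $\rho_i=\rho+|y-x_i|$. By (\ref{kernel}),
\begin{equation}\label{xi}
|\partial^\beta\xi(x)|\lesssim\sqrt\al\,(\rho+|x-y|)^{-5/2-|\beta|}.
\end{equation}
Define
$$h_\tau^0=N^{1/2}\tau^{-1/2}(\rho+|y|)^{-5/2},\qquad h_\tau=h_\tau^0+\sum_i\rho_i^{-5/2},\qquad g_{j,\tau}=\frac{\rho_j}{(d_j+\rho_j)^{7/2}}.$$
Since $\int h_\tau d\tau\lesssim h$, we have $|a(y)\Psi|^2/h\lesssim\al^2\int|f_\tau(y)|^2h_\tau^{-1}d\tau$ for each $X$.

By Sobolev's inequality, $|f_\tau(y)|^2$ is bounded by a constant times the mean of $\sum_{|\beta|\le2}|\rho^{|\beta|}\partial^\beta f_\tau|^2$ over the ball of radius $\rho$ about $y$. On such a ball $h_\tau$ is constant up to a bounded factor, and the mean of $g_j$ is $\lesssim g_{j,\tau}(y)$. Each $\rho^{|\beta|}\partial^\beta f_\tau$ again has the form (\ref{pull}), (\ref{xi}). So it suffices to estimate, for every $f_\tau$ of this form,
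\begin{equation}\label{toest}
\al\iint\|\Theta f_\tau(y)\|^2dy\,d\tau,\qquad
\Theta^2=\frac{\Omega^2}{h_\tau},\qquad \Omega^2=\sum_j(\varrho_j+\varpi)g_{j,\tau}.
\end{equation}
Here we have added $\varpi=\min\{t^{1/2},t^3\}$, so that $|\nabla\varrho|\lesssim t^{-1/2}(\varrho+\varpi)$. Since also $\rho\ge t^{1/2}$, the symmetric function $\Theta(X)$ obeys $|\nabla\log\Theta|\lesssim t^{-1/2}$. Thus Lemma \ref{davies} applies.

{\bf Step 2.} The electrons near the nucleus are too fast for a direct estimate of $J$. We use a local form of the gauge transformation of \cite{BFS,GLL}. Let
$$\gamma(x)=\xi(0)\cdot x\,\Big[1-\zeta\Big(\frac{4|x|}{\rho+|y|}\Big)\Big],\qquad \Gamma=\sum_i\gamma(x_i).$$
Since $i[K,\Gamma]=\sum_i(2\nabla\gamma(x_i)\cdot v_i-i\Delta\gamma(x_i))$, we have $J\Psi=iK\Gamma\Psi+J'\Psi$ with
$$|J'\Psi|\lesssim\sqrt\al\sum_i\rho_i^{-5/2}\big(m_i|v_i\Psi|+\rho_i^{-1}|\Psi|\big),\qquad m_i=\frac{|x_i|}{|x_i|+\rho_i}.$$
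Moreover $t^{-1/2}\|\nabla\Gamma\|_\infty\lesssim h_\tau^0$. Lemma \ref{davies} and Schwarz's inequality give
$$\|\Theta f_\tau\|^2\lesssim\E[\Omega^2h_\tau^0]+\al\sum_i\Big(\|\Omega\rho_i^{-5/4}m_iv_i\Psi\|^2+\E[\Omega^2\rho_i^{-9/2}]\Big).$$
Apply Lemma \ref{vel} to electron $i$, with $F=\Omega\rho_i^{-5/4}m_i$. It shows that (\ref{toest}) is bounded by a constant times
\begin{multline}\label{big}
\sum_j\E\iint g_{j,\tau}\Big\{\al^2\one_j\sum_i\rho_i^{-5/2}+\al(\varrho_j+\varpi)h_\tau^0\\
+\al(\varrho_j+\varpi)\sum_i\rho_i^{-5/2}\Big(1+\frac1{|x_i|+\rho_i}+\frac\al{\rho_i^2}+\frac\al{\rho_j^2}\Big)\Big\}dy\,d\tau .
\end{multline}

{\bf Step 3.} The integral runs over a four-dimensional half-space. We have $g_{j,\tau}\le\rho_j^{-5/2}$ and
\begin{gather*}
\iint\rho_j^{-s}\rho_i^{-s'}\lesssim\br{x_{ij}}^{4-s-s'}\quad(s,s'<4<s+s'),\qquad
\iint\rho_j^{-5/2}h_\tau^0\lesssim N^{1/2}|x_j|^{-3/2},\\
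\iint g_{j,\tau}\rho_j^{-5/2}\lesssim\br{d_j}^{-1},\qquad \iint g_{j,\tau}\rho_j^{-9/2}\lesssim\br{d_j}^{-3}.
\end{gather*}
For $i\ne j$ bound the last parenthesis in (\ref{big}) by $1+2/\rho_i+1/\rho_j$. For $i=j$ use $|x_j|\ge2$ on the support of $\varrho_j$. The terms without $\varpi$ are then bounded by a constant times
$$\al^2\one_ju_j+\varrho_j\Big(\al u_j+\al\sum_{i\ne j}\br{x_{ij}}^{-2}+\al^2\br{d_j}^{-3}\Big),$$
which is admissible. In the terms with $\varpi$, integrate over $y$ first. Their sum is
$$\lesssim\al N^2\int_0^\infty\varpi\,\tau^{-2}(1+\tau^{-1})\,d\tau=\al^2N^2\int_0^\infty\varpi\,t^{-2}(1+\al/t)\,dt\lesssim\al^2N^2 .$$
This proves the theorem.
\end{proof}

\section{LIEB'S INEQUALITY IN THE QUANTIZED FIELD}

\begin{thm}[Removal with the exact self-energy]\label{exact}
$$\sum_j\E\big[\varrho_j(U_j-Z/|x_j|)\big]\lesssim\mathcal E .$$
\end{thm}

\begin{proof}
We treat $j=1$, drop this index from $d,u,S,M$, and sum over $j$ at the end. Let $\vartheta=\frac\pi2(1-\zeta)$ and
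$$F=\sqrt{\varrho_1}\,\sin\vartheta(\al^2u),\qquad F'=\sqrt{\varrho_1}\,\cos\vartheta(\al^2u).$$
Then $|\nabla F|^2+|\nabla F'|^2\lesssim\one_1+\al^2\varrho_1|\nabla u|^2/u$ is admissible. By (\ref{split}), $K+V_1\ge-e_0$, so $-\E[F'^2V_1]\le\E[e_0F'^2+|\nabla F'|^2]$. This is admissible, because $e_0F'^2\lesssim\al\varrho_1u$. It remains to treat $\psi=F\Psi$, on whose support $\al^2u\le2$ and $|x_1|\ge2$.

{\bf Step 1.} Put $z=\br{y-x_1}$ and $\theta(y)=\vartheta(z/d)$. Let $\mathcal J:\mathcal F\to\mathcal F\otimes\mathcal F$ be the second quantization of the isometry $f\mapsto(\sin\theta\,f,\cos\theta\,f)$. It depends on $X$, symmetrically in $x_2,\dots,x_N$. Let $\widetilde H$ be the sum of the free one-electron Hamiltonian, for electron 1 and the first Fock space, and of $H_{N-1}$, for the other electrons and the second Fock space. On $\mathcal J\psi$ we have $\widetilde H\ge e_0+E(N-1)\ge E(N)$. Hence
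\begin{equation}\label{cut}
-\E[F^2V_1]\le\E|\nabla F|^2+\mathcal R,\qquad \mathcal R=(\mathcal J\psi,\widetilde H\mathcal J\psi)-(\psi,(H_N+V_1)\psi).
\end{equation}
We bound $\mathcal R$ by the integral over $X$ of admissible terms and of
$$\fn(X)=\al^{-1}\int M(y)|a(y)\psi|^2dy ,$$
which is controlled by Theorem \ref{cloud}. The calculation is done for vectors with finitely many photons and extended by closure.

We need some properties of $M$. If $z\le4d$, then $\br{y-x_i}\ge\br{x_{1i}}/2$ for $i\ne1$, and $\br y\ge\br{x_1}/2$. There $h\lesssim z^{-3/2}$, and so $M\gtrsim z^{5/2}d^{-7/2}$. If $z\ge d$, then $M^{-1}\lesssim z^{5/2}h$. Integrating the terms of $h$ one by one,
$$\int_{z\ge d}z^{-5/2}h\,dy\lesssim u,\qquad\int_{z\ge d}z^{-s}h\,dy\lesssim\br d^{3-s}S\quad(s>3).$$
Schwarz's inequality therefore gives
\begin{equation}\label{four}
\begin{aligned}
\Big(\int_{z\le2d}|a(y)\psi|\Big)^2&\lesssim d^4\al\fn,&
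\Big(\int_{z\ge d}\frac{|a(y)\psi|}{z^{5/2}}\Big)^2&\lesssim u\,\al\fn,\\
\Big(\int_{z\ge d}\frac{|a(y)\psi|}{z^{4}}\Big)^2&\lesssim d^{-4}\al\fn,&
\Big(\int_{z\ge d}\frac{|a(y)\psi|}{z^{7/2}}\Big)^2&\lesssim\frac S{\br d^{3/2}}\,\al\fn .
\end{aligned}
\end{equation}

{\bf Step 2.} By the integral formula for $\sqrt{-\Delta}$, the field energies contribute
$$\frac1{\pi^2\al}\iint\frac{1-\cos(\theta(y)-\theta(y'))}{|y-y'|^4}\,(a(y)\psi,a(y')\psi)\,dy\,dy' $$
to $\mathcal R$. By symmetry we may suppose $z\le z'$. The kernel vanishes unless $z<2d$ and $z'>d$, and its integral over either variable is $\lesssim1/d$. In the shell $d/2\le z,z'\le4d$ we have $M\gtrsim1/d$, so Schur's test bounds this part by $C\fn$. Otherwise $z'\ge2z$, the kernel is $\lesssim z'^{-4}$, and the left column of (\ref{four}) again gives $C\fn$.

{\bf Step 3.} We turn to the kinetic energies. Let $G_i(y)$ be $G_{x_i}$ in position space; it is real. Put $\kappa_1=\sin\theta$ and $\kappa_i=\cos\theta$ for $i\ne1$, and let $\delta_i=(1-\kappa_i)G_i$. The vector $\mathcal J\psi$ arises from $\psi\otimes(\text{vacuum})$ by a pointwise rotation of the two photon species. Undo this rotation. Then $D_i$, coupled as in $\widetilde H$, produces a term with no photon in the second factor and a term with one. Thus
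\begin{multline*}
\|D_i\mathcal J\psi\|^2=\|\sigma_i\cdot(v_i-\phi(\delta_i))\psi\|^2\\
+\int\big\|\sigma_i\cdot\big((1-\kappa_i^2)^{1/2}G_i(y)\psi\pm i\nabla_i\theta(y)\,a(y)\psi\big)\big\|^2dy .
\end{multline*}
Expand, subtract $\|D_i\psi\|^2$, and commute each $a^*(\delta_i)$ to the left. The constants that arise cancel, because
$$-2(1-\kappa_i)+(1-\kappa_i)^2+(1-\kappa_i^2)=0 .$$
The function $\delta_i$ has norm $\lesssim\al^{-1/2}$. It is supported in $O_1=\{z\ge d\}$ for $i=1$, and in $O_i=\{z\le2d\}$ otherwise. Also $|\nabla_i\theta|\lesssim\br{y-x_i}^{-1}\one_{O_i}$. So what remains is bounded, for each $X$, by a constant times
\begin{multline}\label{rest}
\big(|v_i\psi|+\al^{-1/2}|\psi|\big)|a(\delta_i)\psi|+|a(\delta_i)\psi|^2\\
+\sqrt\al\,|\psi|\int_{O_i}\frac{|a(y)\psi|}{\br{y-x_i}^{7/2}}dy+\int|\nabla_i\theta|^2|a(y)\psi|^2dy .
\end{multline}
The gradient of $\theta$ vanishes unless $d\ge\al/2$ and $d\le z\le2d$. Hence $\sum_i|\nabla_i\theta|^2\lesssim M/\al$, and the last terms sum to at most $C\fn$. For the others we use $|G_i|\lesssim\sqrt\al\br{y-x_i}^{-5/2}$ and (\ref{four}).

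For $i=1$ we get $|a(\delta_1)\psi|^2\lesssim\al^2u\fn\lesssim\fn$. The first three terms of (\ref{rest}) are therefore
$$\lesssim\fn+\al^2u|v_1\psi|^2+\big(\al u+\al^2S\br d^{-3/2}\big)|\psi|^2 ,$$
and Lemma \ref{adm} applies. Here and below, derivatives that fall on $F$ give at most $C|\nabla F|^2|\Psi|^2$.

For $i\ne1$ we get $|a(\delta_i)\psi|\lesssim\al d^2\br{x_{1i}}^{-5/2}\fn^{1/2}$. Since $\sum_{i\neq1}(d/\br{x_{1i}})^{3/2}\le1$, the sum over $i\ne1$ of the first three terms is
$$\lesssim\fn+\al^2\sum_{i\ne1}\frac{d^{5/2}}{\br{x_{1i}}^{7/2}}\Big(|v_i\psi|^2+\big(\al^{-1}+\br{x_{1i}}^{-2}\big)|\psi|^2\Big).$$
The terms with $|\psi|^2$ are admissible. In the terms with $v_i$, sum over the label $j$ of the removed electron first. Then apply Lemma \ref{vel} to electron $i$, with the squared weight $\sum_{j\ne i}\varrho_jd_j^{5/2}\br{x_{ij}}^{-7/2}$. The result is bounded by a constant times the sum over $j$ of the expectations of
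$$\al\varrho_ju_j+\al^2\one_ju_j+\al^2\varrho_j\sum_{i\ne j}\br{x_{ij}}^{-3}+\varrho_j\sum_{|x_i|\le1}d_j^{5/2}\br{x_{ij}}^{-7/2}.$$
The last term is $\lesssim\varrho_j/|x_j|\le\one_j$, so all four are admissible.
\end{proof}

Let $V^\circ(x)=Z/|x|-\sum_{|x_i|\le1}|x-x_i|^{-1}$ be the potential of the nucleus and the inner electrons.

\begin{cl}[Outer electrons]\label{lieb}
There is a constant $C_0$ such that $N\le C_0/\al$ whenever $H_N$ has a ground state. In that state, for $R\ge2$,
\begin{equation}\label{liebineq}
\tfrac14\E[N_{2R}^2]\le\sum_j\E\big[\zeta(|x_j|/R)^6|x_j|V^\circ(x_j)\big]+C(1+\al N)\E N_1+C\al^2N^2 .
\end{equation}
\end{cl}

\begin{proof}
In the first sum of (\ref{budget}), the pairs with $|x_i|\le1$ contribute at most $2\al N\,\E N_1$. For small $\al$, the other pairs are absorbed by half of the corresponding repulsion in Theorem \ref{exact}. Let $\eta\to0$, and use $|x_i|+|x_j|\ge|x_{ij}|$ in the other half. This is (\ref{liebineq}).

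With $R=2$ we obtain $\E[N_4^2]\lesssim N/\al+\al N^2$. Next apply Lemma \ref{vel} with $F_j^2=\min\{\br{x_j},1\}$. Its right side is $\lesssim1/\al$. If $|x_i|,|x_j|\le4$, then $F_i^2+F_j^2\ge|x_{ij}|/4$. Summation over $j$ gives $\E[(N-N_4)^2]\lesssim N/\al$. Thus $N^2\lesssim N/\al+\al N^2$, which bounds $N$.
\end{proof}

\section{ADDING AND REMOVING ONE ELECTRON}

We may now assume that there are at most $C_0/\al$ electrons. By Lemma \ref{apriori}, the field energy of the whole atom is then at most of order $mc^2$. A slow electron meets very little of it, and so can be dressed as if it were alone. We use the first order photon cloud, as in \cite{HS}. Label the additional electron $0$, write $p,\sigma$ for $p_0,\sigma_0$, and put
$$h_a=\frac{\widetilde G_{a,x_0}}{\omega+k^2},\qquad \cS=\sum_a\sigma_a\big(a(h_a)-a^*(h_a)\big),\qquad\cU=e^{\cS}.$$
The unitary $\cU$ commutes with all positions.

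\begin{thm}[Dressing]\label{dress}
Let $0\le n\le C_0/\al$ and $0\le Z\le\kappa/\al$. On $L^2(\R^3;\C^2)\otimes\mathcal H_n$,
$$\tfrac12(K_n+p^2)-C\le\cU^*(K_n+D_0^2-e_0)\,\cU\le\tfrac32(K_n+p^2)+C .$$
\end{thm}

\begin{proof}
Call a form {\it negligible} if for each $\delta>0$ its absolute value is bounded by $\delta(K_n+p^2)+C_\delta$ for all small $\al$.

{\bf Step 1.} Let $\mathfrak M$ be the span of the functions $G_{a,x_0}$, $k_bh_a$, $\widetilde G_{a,x_0}$, $\omega h_a$, $h_a$, and let $\fm$ be the number of photons in $\mathfrak M$. After a translation and a unitary dilation by $\al$, these functions are independent of $\al$ and $x_0$, apart from the factors
\begin{equation}\label{sizes}
\al^{-1/2},\quad\al^{-1/2},\quad\al^{-3/2},\quad\al^{-3/2},\quad\al^{1/2}.
\end{equation}
So a unit vector $f\in\mathfrak M$ is supported in $|k|\lesssim1/\al$ and obeys $|f(k)|\lesssim\al|k|^{-1/2}$. We claim that $\fm/\al$ and $a(f)a(f')/\al$ are negligible, also when the latter is multiplied by a spin matrix.

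For $1\le L\le1/\al$ let $q(p)=\al^2L^2+\min\{\al^2p^2,1\}$ and $\mathcal Y=q(p)H_f$. By Lemma \ref{apriori}, $\mathcal Y\lesssim L^2+p^2+K_n$. Let $f_s$ be the part of $f$ in the dyadic shell $\al|k|\approx s$. Absorption of a photon shifts $p$ by $k$, so Schwarz's inequality in momentum space gives
$$\|a(f_s)\psi\|^2\le\sup_p\int\frac{|f_s(k)|^2dk}{\omega(k)q(p-k)}\ (\psi,\mathcal Y\psi)\lesssim\frac{\al^2s}{s^2+\al^2L^2}\,(\psi,\mathcal Y\psi).$$
Hence $(\sum_s\|a(f_s)\psi\|)^2\lesssim\al L^{-1}(\psi,\mathcal Y\psi)$, and $\fm/\al\lesssim\mathcal Y/L$. Write
$$a(f)a(f')=\sum_s\big[a(f'_{\le s})a(f_s)+a(f_{<s})a(f'_s)\big]$$
and move the first factors to the other side of the inner product. Since $\|f_{\le s}\|\lesssim s$, we find for normalized $\psi$
$$\al^{-1}|(\psi,a(f)a(f')\psi)|\lesssim L^{-1}(\psi,\mathcal Y\psi)+(\psi,\mathcal Y\psi)^{1/2}\lesssim L^{-1}(\psi,\mathcal Y\psi)+L .$$
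Taking $L$ large proves the claim.

{\bf Step 2.} We expand with $\cU^*O\,\cU=O+\int_0^1e^{-s\cS}[O,\cS]e^{s\cS}ds$. The operators $e^{s\cS}$ are uniformly bounded on the domain of each power of $\fm+1$, and
$$[H_f,\cS]=-\sigma\cdot\phi(\omega h),\quad[p_b,\cS]=\sigma\cdot\phi(k_bh),\quad[\phi(f),\cS]=-2\sigma\cdot\re(f,h).$$
By (\ref{sizes}), each further commutator gains $\al^{1/2}$ and raises the degree in the fields by at most one. Let $\Pi$ be the projection onto $\fm=0$. We obtain $\cU^*v_0\,\cU=p+Y+Y'$ with
$$Y_b=A_b(x_0)+\sigma\cdot\phi(k_bh),\qquad\|Y'\Pi\|\lesssim1,\qquad Y'^2\lesssim(\fm+1)/\al .$$
Splitting a vector by $\Pi$ improves this to $Y'^2\lesssim1+\fm/\al$. So $p\cdot Y'+Y'\cdot p$ is negligible. If $Y^-$ and $Y^+$ are the annihilation and creation parts of $Y$, then
$$p\cdot Y+Y\cdot p=2(p\cdot Y^-+Y^+\cdot p)-\sigma\cdot\phi(k^2h).$$
The first term is negligible by Step 1. The second, together with $[H_f,\cS]$, cancels $\sigma\cdot B(x_0)$. Up to negligible terms, therefore, $\cU^*(D_0^2+H_f)\,\cU=p^2+H_f+\mathcal X$, where
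$$\mathcal X=(Y+Y')^2+\big(\cU^*\sigma\cdot B\,\cU-\sigma\cdot B\big)+\big(\cU^*H_f\,\cU-H_f-[H_f,\cS]\big).$$
The operator $\mathcal X$ acts only on the spin and the photons in $\mathfrak M$. Its leading part,
$$\mathcal X_2=Y^2+[\sigma\cdot B,\cS]+\tfrac12[[H_f,\cS],\cS],$$
is $1/\al$ times a quadratic expression in the fields. By Step 1 it differs from its vacuum expectation by a negligible form. The remainder $\mathcal X_3$ satisfies $\pm\mathcal X_3\lesssim(\fm+1)/\al$ and $\|\mathcal X_3\Pi\|\lesssim\al^{-1/2}$. Splitting by $\Pi$ again, it differs from its vacuum expectation by at most $C(1+\fm/\al)$. The vacuum expectation of $\mathcal X$ is a spin matrix, independent of $x_0$ and invariant under rotations. It is therefore a number $e'$.

{\bf Step 3.} For $i\ge1$ we have $\cU^*D_i\,\cU=D_i+b_i$. Here $b_i$ is a function of $x_i$ and $x_0$ with values in the bounded operators. By (\ref{kernel}), its norm is $\lesssim w_i:=\al^2\br{x_i-x_0}^{-2}$. Split at $|p|=1/\al$, and use Hardy's inequality below and $w_i\le1$ above. This shows $w_i\lesssim q(p)$, where now $L=1$. By Lemma \ref{apriori}, the change in $\sum D_i^2$ is bounded by a constant times
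\begin{align*}
\sum_i\big(\al^{2/3}D_iw_iD_i+\al^{-2/3}w_i\big)&\lesssim q(p)\big(\al^{2/3}K_n+\al^{-5/3}\big)\\
&\lesssim\al^{1/3}(K_n+p^2+1).
\end{align*}
We have shown that $\cU^*(K_n+D_0^2-e')\,\cU-K_n-p^2$ is negligible. The case $n=0$ gives $|e_0-e'|\le C$.
\end{proof}

Let $V(z)=Z/|z|-\sum_j|z-x_j|^{-1}$.

\begin{cl}[Removal and insertion]\label{addrem}
Let $1\le N\le C_0/\al$.

(a) For $0\le P\le\al^{-3/2}$, on vectors antisymmetric in the electrons other than $j$,
$$K+V_j+C\ge I(N)+c|x_j|^{-2}+cP^2\big(1-2\cdot\one(|p_j|\le P)\big).$$

(b) Let $0<\delta<|z|$. On vectors in $\mathcal H_N$ that vanish when some $|x_j-z|<\delta$,
$$V(z)\le2K+I(N+1)+C(1+\delta^{-2}).$$
\end{cl}

\begin{proof}
Let $\cU$ refer to electron $j$ and put $\psi'=\cU^*\psi$. By (\ref{split}) and Theorem \ref{dress},
$$(\psi,(K+V_j+C-I(N))\psi)\ge\tfrac12(\psi',(K_{N-1}+p_j^2)\psi').$$
The right side controls $(\psi,|x_j|^{-2}\psi)$ by Hardy's inequality. Moreover
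$$\|\psi-\psi'\|^2\le\|\cS\psi'\|^2\lesssim(\psi',(\al+\al^3H_f)\psi')\lesssim(\psi',(\al+\al^3K_{N-1})\psi').$$
So $P^2\|\one(|p_j|>P)\psi\|^2\lesssim(\psi',(K_{N-1}+p_j^2)\psi')+\al P^2\|\psi\|^2$, and (a) follows.

For (b), take a normalized $f$ supported in the ball of radius $\delta$ about $z$, radial about $z$, with $\|\nabla f\|\lesssim1/\delta$. Use $\cU(f\otimes\psi)$ as a trial vector for $H_{N+1}$. Antisymmetrization does not change its energy, since the permuted terms have disjoint supports. By Newton's theorem the new electron has potential energy $-V(z)$. Now apply the upper bound in Theorem \ref{dress}.
\end{proof}

\section{TWO SCREENING BOUNDS}

In this section we assume
\begin{equation}\label{hyp}
Z\ge1,\qquad1\le N\le C_0/\al,\qquad I(N+1)\le b
\end{equation}
for a constant $b$. No ground state is needed, and the field enters only through (\ref{ims}) and Corollary \ref{addrem}. There will be a small parameter $\eps$. Constants $c,C$ do not depend on $\eps$ or $b$, while $C_\eps$ and the required smallness of $\al$ may depend on both.

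Let $\mu$ be a smooth, radially decreasing probability density that is positive exactly in the open unit ball. Let $\mu_x$ be $\mu$ centered at $x$ and scaled to the radius $\eps|x|$. The smeared potential is
$$\Phi(y)=\frac Z{|y|}-\sum_j\big(\mu_{x_j}*|\cdot|^{-1}\big)(y),$$
and $\Phi^\circ\ge\Phi$ is defined in the same way with only the electrons in $|x_j|\le1$. Both are subharmonic in $y\ne0$. By Newton's theorem,
\begin{equation}\label{newton}
\frac1{|y-x|}-\big(\mu_x*|\cdot|^{-1}\big)(y)=\int_{|x'-x|>|y-x|}\Big(\frac1{|y-x|}-\frac1{|x'-x|}\Big)\mu_x(x')\,dx' .
\end{equation}
In particular, $V\le\Phi$ and $V_j\le\Phi(x_j)+C/(\eps|x_j|)$.

We write $r=|y|$ and $\ell=\eps r$, and $n(y,s)$ is the number of electrons in the ball $B(y,s)$. Then
$$\ell^{-3}n(y,\ell/4)\lesssim\Delta\Phi(y)\lesssim\ell^{-3}n(y,2\ell).$$

Let $0\le\chi\le1$ be supported in a ball of radius $\lesssim\ell$, and put $\chi_j=\chi(x_j)$. The trace of $\chi\one(|p|\le P)\chi$ is $\lesssim P^3\ell^3$. Corollary \ref{addrem}(a) and the Pauli principle give, for $\psi\in\mathcal H_N$ with $\|\psi\|\le1$,
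\begin{equation}\label{pauli}
cP^2\Big(\sum_j\|\chi_j\psi\|^2-CP^3\ell^3\Big)\le\sum_j\big(\chi_j\psi,(K+V_j+C-c|x_j|^{-2})\chi_j\psi\big).
\end{equation}

\begin{thm}[Upper bound]\label{upper}
There is a constant $A_0$ such that, for all small $\eps$ and all $y\ne0$,
$$\Phi(y)\le A_0|y|^{-4}+C_\eps+2K .$$
\end{thm}

\begin{proof}
Let $Q$ be the supremum of $\E[\Phi(y)-2K]-A_0|y|^{-4}$ over all $y\neq0$ and all normalized states. It is finite, and we may suppose $Q>0$. Take a state for which the supremum over $y$ exceeds $Q/2$. Since $\Phi\le Z/|y|$, it is attained at some $y$. Put $w=A_0r^{-4}$. At the maximum $\E\Delta\Phi(y)\le12w/r^2$, so $\E n(y,\ell/4)\lesssim\ell^3w/r^2$.

Let $z\in B(y,\ell/8)$ and $\delta\le\ell/16$. Choose a partition $F^2+F'^2=1$ that depends on $\min_j|x_j-z|/\delta$, with $F=0$ below 1 and $F'=0$ above 2. Use Corollary \ref{addrem}(b) on the first piece and the definition of $Q$ on the second. By (\ref{ims}),
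$$\E[V(z)-2K]\le b+C(1+\delta^{-2})+(2w+Q)\,\E n(z,2\delta).$$
Average over $z$. The mean of $\E n(z,2\delta)$ is $\lesssim\delta^3w/r^2$.

The mean of $V(z)$ is at least $\Phi(y)-C\ell^2\Delta\Phi(y)$. Indeed, an electron within $\ell/4$ of $y$ contributes at most $C/\ell\lesssim\ell^2\mu_{x_j}(y)$ to the difference. Any other electron contributes (\ref{newton}), which is $\lesssim\ell^2\mu_{x_j}(y)$ because $\mu$ decreases. Thus
$$w+Q/2\le C\eps^2w+b+C(1+\delta^{-2})+C(w+Q)\,\delta^3w/r^2 .$$
Choose $\delta=\min\{c(r^2/w)^{1/3},\ell/16\}$, so that the last term is at most $(w+Q)/4$. Then $\delta^{-2}\lesssim(A_0^{2/3}+1)r^{-4}+\eps^{-4}$. For $A_0$ large and $\eps$ small we conclude that $Q\le C_\eps$.
\end{proof}

We shall also need $\Phi$ at the position of an electron. Let $\beta^2$ be a radial probability density supported in $B(0,\ell)$, with $\beta$ a rescaling of a fixed smooth function. Let $F_j=F(X)\chi_j$ with $F$ symmetric. Suppose that $z\neq0$ and $\Phi(z)\le\overline W+2K$ for all $z$ within $\ell$ of the support of $\chi$. Then
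\begin{equation}\label{atelectron}
\sum_j\E[F_j^2\Phi(x_j)]\le\sum_j\big(F_j\psi,(2K+\overline W+C\ell^{-2})F_j\psi\big).
\end{equation}
To see this, put $\Gamma_z^2=\sum_jF_j^2\beta(x_j-z)^2$, a symmetric function. By subharmonicity the left side is at most $\int\E[\Gamma_z^2\Phi(z)]dz$. Apply the hypothesis to $\Gamma_z\psi$. Then use (\ref{ims}), together with $\int\Gamma_z^2dz=\sum F_j^2$ and
$$\int|\nabla\Gamma_z|^2dz\le\sum_j\big(|\nabla F_j|^2+C\ell^{-2}F_j^2\big).$$

\begin{lm}[Local electron numbers]\label{count}
For small $\eps$ there is $B_0=B_0(\eps,b)$ such that, with
$$W(y)=\min\{Z/r,\,A_0r^{-4}\}+B_0(1+r^{-2}),$$
we have $n(y,10\ell)\le C\big(\ell^3W(y)^{3/2}+\ell K\big)$ for $r\ge2/Z$. Moreover $n(0,2/Z)\le C_\eps(1+K/Z)$.
\end{lm}

\begin{proof}
For large $B_0$ we have $\Phi\le W+2K$ and $W\ell^2\ge B_0\eps^2\ge1$. Let $r\ge1/Z$. Take $\chi=1$ on $B(y,\ell/8)$, supported in $B(y,\ell/4)$, and put $n=\sum\chi_j^2$. By (\ref{newton}), $V_j\le\Phi(x_j)+C/\ell-cn/\ell$ where $\chi_j\ne0$.

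Let $P^2=C_1W(y)$, which is less than $\al^{-3}$ for small $\al$. Put $M=P^2\ell$ and $F=(1+n/M)^{-1/2}$. Apply (\ref{pauli}) to $F\psi$ and use (\ref{atelectron}). For $C_1$ large we get
$$cP^2\,\E n=c\,\E[(P^2+n/\ell)\,nF^2]\le CP^5\ell^3+3\sum_j(F_j\psi,KF_j\psi).$$
Now $\sum F_j^2+MF^2=M$ and $(F\psi,KF\psi)\ge0$. By (\ref{ims}), the last sum is at most $M\,\E K+\sum\E|\nabla\chi_j|^2$. Hence
\begin{equation}\label{doubling}
\E n(y,\ell/8)\le C\big(\ell^3W^{3/2}+\ell\,\E K\big)+\frac C{B_0\eps^2}\,\E n(y,\ell/4).
\end{equation}
The same holds for the balls $B(0,1/Z)\subset B(0,2/Z)$, with $\ell=1/Z$ and $W=B_0Z^2$. There we use $V_j-c|x_j|^{-2}\le CZ^2-Z(n-1)/4$ in place of (\ref{atelectron}).

Fix the state. Let $\Sigma$ be the supremum, over all these inner balls, of the left side of (\ref{doubling}) divided by $\ell^3W^{3/2}+\ell\,\E K$. It is finite. Each doubled ball is covered by $C_\eps$ inner balls, whose $\ell$ and $W$ are comparable to its own, with constants that depend on $\eps$ but not on $B_0$. So $\Sigma\le C+\Sigma/2$ for $B_0$ large. A covering of $B(y,10\ell)$ completes the proof.
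\end{proof}

\begin{thm}[Lower bound]\label{lower}
There are positive constants $a,\delta_0,\eps,\lambda_0,Z_0$ such that, for $Z\ge Z_0$ and $|y|\ge r_*:=\delta_0Z^{-1/3}$,
$$\Phi^\circ(y)+\lambda_0|y|^{-1/2}K\ge a|y|^{-4}-C_\eps .$$
\end{thm}

\begin{proof}
Put $w(y)=a|y|^{-4}$ and $\lambda(y)=\lambda_0|y|^{-1/2}$, with $\lambda_0\ge1$.

{\bf Step 1.} Let $r_*/2\le r\le r_*$. Cover the unit ball by $C_\eps\log Z$ balls from Lemma \ref{count}, with bounded overlap. Since
$$\int\min\{Z/|x|,A_0|x|^{-4}\}^{3/2}\,|x-y|^{-1}dx\le CZ^{4/3},$$
we obtain
$$\Phi^\circ(y)\ge(\delta_0^{-1}-C)Z^{4/3}-C_\eps(r_*^{-1}+K)\log Z .$$
Fix $\delta_0=1/(4C)$ and require $a\le\delta_0^3/32$. For $Z\ge Z_0(\eps,b)$ it follows that $\Phi^\circ+\lambda K\ge w$ in this shell.

{\bf Step 2.} Let $Q$ be the least number such that
$$\mathcal K(y):=\Phi^\circ(y)+\lambda(y)K+Q\ge w(y)\qquad\text{for all }|y|\ge r_*/2 .$$
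It is finite, and we may suppose $Q>0$. Take a sequence of states $\psi$ along which $\inf_y\E[\mathcal K(y)-w(y)]\to0$; the symbol $o(1)$ refers to this sequence. This function of $y$ is at least $Q$ in the shell of Step 1 and tends to $Q$ at infinity. So its infimum is attained at a point $y$ with $r>r_*$. There its Laplacian is nonnegative:
$$\E\Delta\Phi^\circ(y)\ge r^{-2}\big(12w+\tfrac14\lambda\,\E K\big)>0 .$$
In particular $r\le2$.

Take $\chi=1$ on $B(y,2\ell)$, supported in $B(y,3\ell)$, and define
$$n=\sum\chi_j^2,\qquad\nu=\E n,\qquad k=\re(n\psi,K\psi),\qquad\iota=\ell^{-2}\,\E n(y,10\ell).$$
All localization errors below are $O(\iota)$. For instance, $(\sqrt n\psi,K\sqrt n\psi)=k+O(\iota)$, so $k\ge-C\iota$. The inequality for the Laplacian and Lemma \ref{count} give
\begin{equation}\label{nu}
\nu\gtrsim\ell^3r^{-2}(w+\lambda\,\E K),\qquad\iota\le C_\eps r^{-2}\nu .
\end{equation}
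From here on $C_\eps$ may also depend on $a$ and $\lambda_0$. The second bound is the reason for making $\lambda$ strictly superharmonic. By (\ref{pauli}) with $P^3=cw/r^2$,
\begin{equation}\label{fermi}
ca^{2/3}r^{-4}\nu\le k+C\iota+C\nu/\ell+\sum_j\E[\chi_j^2\Phi^\circ(x_j)] .
\end{equation}

{\bf Step 3.} We bound the last sum by a Harnack inequality. For symmetric $F$ let $\mathcal L_z(F)=\re(F\psi,\mathcal K(z)\psi)$. Since $\mathcal K(z)\ge0$, we have $\mathcal L_z(F^2)\ge-\lambda(z)\E|\nabla F|^2$.

Let $\mathcal B=B(y,4\ell)$ and $\Gamma_z^2=\sum\chi_j^2\beta(x_j-z)^2$. Choose $C_2$ with $2\beta^2\le C_2/|\mathcal B|$. Apply the last inequality to
$$F^2=\sum_j\chi_j^2\big(C_2/|\mathcal B|-\beta(x_j-z)^2\big)$$
and integrate over $z\in\mathcal B$. With $\lambda=\lambda(y)$, this gives
\begin{equation}\label{harnack}
\int\mathcal L_z(\Gamma_z^2)\,dz\le\frac{C_2}{|\mathcal B|}\int_{\mathcal B}\mathcal L_z(n)\,dz+C\lambda\iota .
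\end{equation}
Because $\Phi^\circ$ is subharmonic, $K\ge0$ and $\lambda(z)\ge\lambda/2$, the left side is at least
$$\sum_j\E[\chi_j^2\Phi^\circ(x_j)]+Q\nu+\lambda k/2-C\lambda\iota .$$

On the right side, the mean of $\lambda(z)$ is at most $\lambda$, and the mean of $\Phi^\circ(z)$ is at most $\Phi^\circ(y)+Cn(y,10\ell)/\ell$. Lemma \ref{count}, applied to $\sqrt n\psi$, then bounds the mean of $\mathcal L_z(n)$ by
$$\mathcal L_y(n)+C\ell^2W^{3/2}\nu+Ck+C\lambda\iota .$$
Finally, $\mathcal L_y(n)=w\nu+o(1)$. This is Schwarz's inequality for the nonnegative form $\mathcal K(y)-w$, which tends to zero on $\psi$ and stays bounded on $n\psi$.

Insert all this into (\ref{fermi}). For $\lambda_0$ large, the term $\lambda k/2$ dominates the other multiples of $k$, up to $C\lambda\iota$. Also $\ell^2W^{3/2}\le C\eps^2r^{-4}+C_\eps/r$. By (\ref{nu}), $\nu$ stays away from zero along the sequence. Dividing by it,
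$$ca^{2/3}r^{-4}+Q\le C(a+\eps^2)r^{-4}+C_\eps r^{-5/2}+o(1).$$
Choose $a$, and then $\eps$, so small that $C(a+\eps^2)\le ca^{2/3}/2$. Then
$$Q\le\sup_{r>0}\big(C_\eps r^{-5/2}-ca^{2/3}r^{-4}/2\big),$$
which is a constant.
\end{proof}

\section{PROOF OF THEOREM \ref{main}}

\begin{proof}
We fix $\eps$ as in Theorem \ref{lower} and no longer display it.

{\bf Step 1.} By Corollary \ref{lieb}, $N=N_{\max}\le C_0/\al$. Since $H_{N+1}$ has no ground state, (A) and (B) give $N'\le N$ with $E(N+1)=E(N')+E^0(N+1-N')$. Theorem \ref{dress} with $Z=0$ shows $E^0(n+1)\ge E^0(n)+e_0-C$ for $n\le N$, because the repulsion is positive. By (A),
$$E(N+1)\ge E(N')+E^0(N-N')+e_0-C\ge E(N)+e_0-C .$$
So (\ref{hyp}) holds. Let $\Psi$ be a ground state of $H_N$.

{\bf Step 2.} The mean of $\Phi^\circ$ over the sphere $|y|=2$ is $(Z-(N-N_1))/2$. For $Z\ge Z_0$, Theorem \ref{lower} therefore gives
\begin{equation}\label{inner}
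N-\E N_1\le Z+C .
\end{equation}
For $Z<Z_0$ the same follows from Lemma \ref{count}.

{\bf Step 3.} Let $R\ge4$. Take $\chi=1$ on $1\le|x|\le2R$, supported in $1/2<|x|<4R$, and $n=\sum\chi_j^2$. By Lemma \ref{count}, the number of electrons in the larger shell is at most $C_R(1+K)$. Apply this first to $\Psi$ and then to $\sqrt n\Psi$. We get $\E[(N_1-N_{2R})^2]\le\E[n^2]\le C_R$.

For $|x|\ge2$ the function $V^\circ=\Phi^\circ$ is harmonic, and it vanishes at infinity. So it is the integral of its values on $|z|=2$ against the Poisson kernel $\mathcal P(x,z)=(|x|^2-4)/(8\pi|x-z|^3)$. The sum in (\ref{liebineq}) thus equals $\int_{|z|=2}\E[\Gamma_z^2\Phi^\circ(z)]\,dS(z)$, where now
$$\Gamma_z^2=\sum_j\zeta(|x_j|/R)^6|x_j|\mathcal P(x_j,z),\qquad\Gamma_z^2+|\nabla\Gamma_z|^2\lesssim N_1 .$$
Theorem \ref{upper}, applied to $\Gamma_z\Psi$, gives $\E[\Gamma_z^2\Phi(z)]\lesssim\E N_1$. Moreover
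$$\Phi^\circ(z)-\Phi(z)\lesssim\sum_{|x_i|>1}|x_i|^{-1}\le N_{2R}/R+(N_1-N_{2R}).$$
Since $\al N\le C_0$, inequality (\ref{liebineq}) becomes
$$\E[N_{2R}^2]\le\frac CR\,\E[N_{2R}^2]+C_R\Big(1+\E[N_{2R}^2]^{1/2}\Big).$$
Fixing $R$ large, we obtain $\E N_1\le C$. With (\ref{inner}), this proves $N_{\max}\le Z+C$.

{\bf Step 4.} The number of integers in $[Z,N_{\max}]$ is now bounded. By Step 1 and downward induction, it suffices to show that (\ref{hyp}) and $N\ge Z$ imply $I(N)\le C(b)$.

Take states $\psi$ with $\E K\to0$. For bounded $Z$, Corollary \ref{addrem}(a) with $P=0$ gives $I(N)\le CZ^2$. For large $Z$, average Theorem \ref{lower} over the sphere $|y|=2r_0$, where $r_0$ is a small constant. This gives
$$Z-(N-\E N_{r_0})\ge2r_0\big(a(2r_0)^{-4}-C-o(1)\big)\ge1 .$$
Hence $\E N_{r_0}\ge1$. Let $\chi(x)=\zeta(2|x|/r_0)$ and $n=\sum\chi_j^2$, so that $\E n\ge1$. Corollary \ref{addrem}(a) and (\ref{atelectron}), with $\ell=r_0/4$, yield
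$$I(N)\,\E n\le C\,\E n+3\re(n\psi,K\psi)+3\sum_j\E|\nabla\chi_j|^2 .$$
The middle term tends to zero, and the last is bounded by Lemma \ref{count}. Thus $I(N)\le C$.
\end{proof}

\appendix
\section{Appendix: TWO AUXILIARY ESTIMATES}

The first estimate is proved by Davies' method \cite{D}.

\begin{lm}[Weighted semigroup bounds]\label{davies}
Let $\Theta>0$ and $\Gamma$ be real, bounded, symmetric Lipschitz functions of $X$, with $|\nabla\log\Theta|\lesssim t^{-1/2}$. Let $\psi\in\mathcal H_N$ and $K\Psi=0$. Then
$$\|\Theta e^{-tK}\psi\|\lesssim\|\Theta\psi\|,\qquad\|\Theta Ke^{-tK}\Gamma\Psi\|\lesssim t^{-1/2}\|\nabla\Gamma\|_\infty\|\Theta\Psi\| .$$
\end{lm}

\begin{proof}
Let $f$ be real, bounded and symmetric, with $|\nabla f|\le\beta:=Ct^{-1/2}$. As forms,
$$K_f:=e^fKe^{-f}=K-|\nabla f|^2+[f,K].$$
From $e^{\pm if}Ke^{\mp if}\ge0$ we get $\pm i[f,K]\le K+\beta^2$. So the numerical range of $K_f+2\beta^2$ lies in the sector $|\arg z|\le\pi/4$. Therefore $\|e^{-tK_f}\|+t\|K_fe^{-tK_f}\|\lesssim1$.

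Take $f=\log(\Theta+\eta)$ and let $\eta\to0$ at the end. This gives the first bound. The entire function $z\mapsto e^{z\Gamma}K_fe^{-tK_f}e^{-z\Gamma}$ is $O(1/t)$ for $|z|\le t^{-1/2}/\|\nabla\Gamma\|_\infty$, since the imaginary part of $z$ acts unitarily. Cauchy's estimate gives $\|[\Gamma,K_fe^{-tK_f}]\|\lesssim t^{-1/2}\|\nabla\Gamma\|_\infty$. It remains to note that $Ke^{-tK}\Gamma\Psi=[Ke^{-tK},\Gamma]\Psi$.
\end{proof}

\begin{lm}[Total field energy]\label{apriori}
Let $n\le C_0/\al$ and $0\le Z\le\kappa/\al$, and put $T=\sum p_j^2$. On $\mathcal H_n$,
$$T+\sum_jD_j^2\lesssim K_n+\al^{-7/3},\qquad H_f\lesssim K_n+\al^{-2}.$$
\end{lm}

\begin{proof}
Complete the square in $a(k)$ and majorize the cutoff by a Gaussian. This gives
$$\pm\sum_j\sigma_j\cdot B(x_j)\le\tfrac14H_f+\frac C\al\sum_{i,j}e^{-|x_{ij}|^2/\al^2}\le\tfrac14H_f+\frac C\al\sum_Qn_Q^2 ,$$
where $n_Q$ counts the electrons in a cube $Q$ of a grid of side $\al$. Neumann bracketing and the Pauli principle give $T\gtrsim\al^{-2}\sum_Q(n_Q-2)_+^{5/3}$. So $\sum n_Q^2\lesssim n+n^{1/3}\al^2T$, and
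\begin{equation}\label{spin}
\pm\sum_j\sigma_j\cdot B(x_j)\le\tfrac14H_f+C\al^{-2}+C\al^{2/3}T .
\end{equation}

Let $V_C$ be the total Coulomb potential and $E_S$ the bottom of the spectrum of $T+V_C$. Filling hydrogen levels shows $0\ge E_S\ge-CZ^2n^{1/3}\ge-C\al^{-7/3}$. By scaling, $sT+V_C\ge E_S/s$ for $s>0$. The photon vacuum as a trial state gives $E(n)\le E_S+C\al^{-2}$.

We have $A(x)^2\lesssim\al H_f+1/\al$, and $v_j^2\ge s(p_j^2-2A(x_j)^2)$ for $0<s\le1/2$. With a small constant $s$ and (\ref{spin}), it follows that
\begin{equation}\label{crude}
T+H_f\lesssim K_n+\al^{-7/3}.
\end{equation}
Since $\sum D_j^2\lesssim T+H_f+\al^{-2}$, this proves the first claim.

Let $\Xi=\sum_{i,j}\br{x_{ij}}^{-2}$ and let $L$ be a large constant. Localize to the regions $\Xi\ge L\al^{-10/3}$ and $\Xi\le2L\al^{-10/3}$. Since $|\nabla\Xi|\lesssim\Xi/\al$, the error is $O(\al^{-2})$.

Hardy's inequality gives $\Xi\le n\al^{-2}+4nT$. For vectors supported in the first region, therefore, $T\gtrsim L\al^{-7/3}$. If $L$ is large, (\ref{crude}) then yields $H_f\lesssim K_n$.

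In the second region, consider the Gram matrix of the vectors $\omega^{-1/2}G_{a,x_j}$. By (\ref{kernel}) its entries are $\lesssim\al^2\br{x_{ij}}^{-1}$, so its norm is $\lesssim\al^2\Xi^{1/2}\lesssim\al^{1/3}$. Hence $\sum_{a,j}a^*(G_{a,x_j})a(G_{a,x_j})\lesssim\al^{1/3}H_f$, and
$$2\sum_jp_j\cdot A(x_j)\ge-\tfrac14H_f-C\al^{1/3}T .$$
Dropping the $A^2$ terms and using (\ref{spin}), we find
$$H_n\ge(1-C\al^{1/3})T+V_C+\tfrac12H_f-C\al^{-2}\ge E(n)+\tfrac12H_f-C\al^{-2}.$$
This proves the second claim.
\end{proof}

\end{document}
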